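\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Sat}{\mathrm{Sat}}
\newcommand{\Low}{\mathrm{Low}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\bal}{\mathrm{bal}}
\newcommand{\Ball}{\mathrm{Ball}}

\title{Virtual circuits in undirected networks:\\ unknown durations without rerouting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the online routing of virtual circuits of unknown duration in an arbitrary undirected network $G$ with $n$ vertices and integer capacities. We give a deterministic algorithm which serves an unbounded sequence of requests of two kinds:
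\begin{enumerate}
\item Connect two given vertices by a path carrying a given weight, at most $1$. The active connections are promised to satisfy the cut condition.
\item Terminate a given connection.
\end{enumerate}
A path is never changed once it is chosen, and the congestion is $O(\log^2 n\,(\log\log n)^3)$ at all times. As a consequence, we obtain a deterministic algorithm with polylogarithmic competitive ratio for arbitrary capacities and weights. Earlier polylogarithmic guarantees for general networks, going back to Awerbuch, Azar, Plotkin and Waarts (1994), either reroute active connections or assume that the requests do not depend on the algorithm's random choices. In directed networks rerouting is known to be necessary. Our result shows that in undirected networks it is not.
\end{abstract}

\section{Introduction}

Virtual circuit routing is one of the basic problems in the theory of online algorithms. Calls between pairs of vertices of a capacitated network arrive one at a time, and each must be given a path immediately. The aim is to minimise the \emph{congestion}, the largest ratio between the load of an edge and its capacity. If calls last forever, then the deterministic algorithm of Aspnes, Azar, Fiat, Plotkin and Waarts \cite{AAFPW} is $O(\log n)$-competitive. This is optimal already in grids \cite{BL,MMVW}.

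Here we consider calls of \emph{unknown duration}: the adversary may end any call at any moment.

\paragraph{Why removals are difficult.} Removals allow the adversary to keep only the worst decisions of an algorithm. Suppose, for instance, that paths are drawn at random from a distribution which spreads them well. The adversary fixes an edge $e$, repeats a call until its path happens to use $e$, keeps that call, and moves on to the next one. A rule which avoids heavily loaded edges faces a similar danger, as temporary calls can steer a path towards $e$ and then disappear.

\paragraph{Previous results.} Azar, Broder and Karlin \cite{ABK} proved that online load balancing of temporary jobs on $k$ machines has competitive ratio $\Omega(\sqrt k)$. This gives a polynomial lower bound for routing. In response, Awerbuch, Azar, Plotkin and Waarts \cite{AAPW} allowed each call to be rerouted $O(\log n)$ times, and recovered the ratio $O(\log n)$ (see also \cite{EM}). However, the reduction from load balancing relies on directed edges to keep a job away from the machines it may not use. It leaves open whether rerouting is needed in undirected networks.

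Two lines of work give partial answers. The oblivious routing schemes of R\"acke \cite{R02,R08} apply to all undirected networks and never reroute. They select paths at random, and give congestion $O(\log n)$ on feasible sequences of polynomial length which are fixed in advance, but they are exposed to the attack above. Haeupler and Paramonov \cite{HP} recently showed how to protect such schemes from an adaptive adversary by resampling active paths, which is again rerouting.

The other line gives deterministic algorithms without rerouting, but only in special graphs. These include the nonblocking networks of Feldman, Friedman and Pippenger \cite{FFP} and of Arora, Leighton and Maggs \cite{ALM}. Extending a result of Alon and Capalbo \cite{AC} to removals, Dragani\'c and Nenadov \cite{DN} handled all sufficiently strong regular expanders.

\paragraph{Our contribution.} We show that a polylogarithmic competitive ratio can be achieved in every undirected network, deterministically and without rerouting. To our knowledge, no such bound was known even for randomised algorithms against an adaptive adversary.

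The online part of our algorithm rests on the idea behind the \textsc{Edge-Oracle} of \cite{DN}. A vertex which is running out of options reserves edges before it needs them, and these reservations are counted as load. Expansion stops the resulting cascade. A general network need not expand, so we run such oracles in a virtual network assembled from expanders, which is embedded into $G$ once and for all along a hierarchy of clusters. Most of the work goes into making the embedding cheap. Placing a standard nonblocking network in each cluster would multiply the loss of the hierarchy, which is $O(\log^2 n\log\log n)$ in \cite{HHR}, by the logarithmic depth of that network. We avoid this by placing deeper layers of the network in smaller regions of the cluster.

After stating the results, we describe the oracle in Section \ref{sec:oracle} and the hierarchy in Section \ref{sec:hierarchy}. Section \ref{sec:routing} combines them into the routing algorithm.

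\subsection{Online routing without rerouting}

Let $G$ be a connected undirected graph with positive integer capacities $c_e$. A \emph{call} $(a,b,w)$ consists of two distinct vertices and a weight $w>0$. A set of calls satisfies the \emph{cut condition} if, for every cut, the total weight of the calls it separates is at most its capacity. In the \emph{$\alpha$-Circuit game} on $G$, Adversary sees all previous moves of Router and issues requests of the following kinds.
\begin{itemize}
\item \textsc{Connect $a$ $b$ $w$}: A call $(a,b,w)$ with $w\le 1$ becomes active, and Router assigns to it a path from $a$ to $b$. The active calls, including the new one, must satisfy the cut condition.
\item \textsc{Disconnect}: A specified active call is discarded together with its path.
\end{itemize}
Router may not change the path of an active call. She wins if the total weight of the paths through each edge $e$ never exceeds $\alpha c_e$, however long the game lasts.

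\begin{thm}\label{thm:main}
On every connected undirected graph with $n$ vertices and positive integer capacities, Router has a deterministic winning strategy in the $\alpha$-Circuit game for $\alpha=O(\log^2 n\,(\log\log n)^3)$. After pre-processing the graph, she answers each request in time polynomial in the total capacity.
\end{thm}

For calls of weight $1$, this says that the paths can be kept edge-disjoint once every edge $e$ is replaced by $\alpha c_e$ parallel edges.

Our second theorem makes no assumption on the calls. Let $\mathrm{OPT}_t$ be the least congestion with which the calls active at time $t$ can be routed, each along one path. An algorithm is \emph{$R$-competitive} if its congestion at each time $T$ is at most $R\cdot\max_{t\le T}\mathrm{OPT}_t$. Note that the benchmark may reroute freely.

\begin{thm}\label{thm:competitive}
There is a deterministic $O(\log^3 n\,(\log\log n)^3)$-competitive algorithm for routing calls of unknown duration, without rerouting, in undirected networks with arbitrary positive capacities and weights. If all capacities are equal, or all weights are equal, then the ratio improves to $O(\log^2 n\,(\log\log n)^3)$.
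\end{thm}

We do not determine the optimal ratio: the best lower bound we know is the $\Omega(\log n)$ bound for permanent calls. Also, as in \cite{R02}, our pre-processing solves partitioning problems exactly, and we do not claim that it runs in polynomial time.

\subsection{Notation}

Logarithms are to base $2$. Throughout, $V=V(G)$ and
$$
L=\lceil\log n\rceil+1,\qquad \Lambda=\lceil\log L\rceil+1,\qquad K=30L\Lambda^2 .
$$
We write $c(U,U')$ for the capacity of the edges between disjoint sets $U$ and $U'$. For $U\subseteq S\subseteq V$, let
$$
\partial U=c(U,V\setminus U),\qquad \partial_SU=c(U,S\setminus U),\qquad \ext_S(U)=c(U,V\setminus S).
$$
We view $\ext_S$ as a measure on $S$. For a partition $\mathcal P$ of a vertex set, $\cut(\mathcal P)$ is the capacity of the edges joining different parts.

A \emph{length function} $\ell\ge0$ on the edges of a graph has volume $\vol(\ell)=\sum_e c_e\ell_e$. It defines distances $d(u,v)$ and closed balls $\Ball(x,r)$ in that graph.

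For measures $\mu,\nu$ on $V$, the \emph{demand} $\mu\times\nu$ asks for $\mu(u)\nu(v)$ units of flow between $u$ and $v$, for each ordered pair $(u,v)$. Demands are routed fractionally. By linear programming duality (see \cite{LR}), a demand $\mathcal D$ is routable in a connected graph with congestion $\alpha$ if and only if $\sum_{u,v}\mathcal D(u,v)d(u,v)\le\alpha\,\vol(\ell)$ for all $\ell$. If $\mu,\nu,\pi$ are probability distributions, then concatenating paths turns a routing of $\mu\times\pi+\nu\times\pi$ into a routing of $\mu\times\nu$. We call this routing \emph{through $\pi$}.

\section{Load-Oracle: a data structure for forwarding weight}\label{sec:oracle}

The next lemma passes weighted tokens from one set of vertices to another without overloading any vertex. It is a weighted form of the \textsc{Edge-Oracle} of \cite{DN}, from which we take the use of saturated vertices, low vertices and reserved edges. That data structure builds on \cite{Agg,FFP}, and a related reservation scheme appears in \cite{BZ}. Where \cite{DN} searches for alternating walks, we orient a sparse subgraph.

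The \emph{load} of an edge is the weight of the tokens on it. The load of a vertex is the total load of its edges.

\begin{lem}\label{lem:oracle}
There is a constant $D\ge4$ such that the following holds for all positive integers $N'\le N\le 3N'$. There is a bipartite multigraph with parts $A$ and $B$ of sizes $N$ and $N'$, with degrees $D$ in $A$ and at most $3D$ in $B$, and a deterministic data structure \textsc{Load-Oracle} which supports two requests, starting with no tokens:
\begin{itemize}
\item \textsc{add-token $v$ $w$}: Put a token of weight $w\in(0,1]$ on some edge at $v\in A$. This is allowed only if, counting the new token, $\load(v)\le D/2$ and the total weight is at most $4N'$.
\item \textsc{remove-token}: Remove a specified token.
\end{itemize}
Tokens are never moved. Every edge always has load at most $2$, and every vertex of $B$ has load at most $D/2$. Each request takes time polynomial in $N$.
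\end{lem}

\begin{proof}
Let $\gamma=1/1000$. Choose $D\ge200/\gamma$ such that for every $N$ there is a $D$-regular multigraph on $N$ vertices, with loops allowed, whose non-trivial eigenvalues are at most $\gamma D/2$ in absolute value. Powers of a standard expander family have this property \cite[Chapter 21]{AB}. Take the bipartite double cover of this multigraph, call one side $A$, and merge the other side into $N'$ groups of size at most $3$ to form $B$. For $A'\subseteq A$ with $|A'|\le\gamma N/6$ and any $B'\subseteq B$, the expander mixing lemma gives
\begin{equation}\label{eq:sparse}
e(A',B')\le \frac{3D|A'||B'|}{N}+\frac{\gamma D}{2}\sqrt{3|A'||B'|}\le\gamma D(|A'|+|B'|).
\end{equation}

The data structure keeps a set $\Low\subseteq A$, initially empty, and marks some edges at vertices of $\Low$ as \emph{reserved}. With respect to the current state, define
$$
\sigma(y)=\load(y)+2e(\Low,\{y\}),\qquad \Sat=\{y\in B:\sigma(y)\ge D/4\}.
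$$
We process \textsc{add-token $v$ $w$} as follows, where $\Sat_0$ denotes $\Sat$ before the request.
\begin{enumerate}
\item Put the token on an edge at $v$ of load less than $1$. If $v\in\Low$, use a reserved edge. Otherwise, use an edge which ends outside $\Sat_0$.
\item While some vertex of $A\setminus\Low$ has at least $D/4$ edges to $\Sat$, add it to $\Low$.
\item Orient the edges at the newly added vertices so that all out-degrees, in $A$ and in $B$, are at most $2\gamma D$. Reserve those which are directed from $B\setminus\Sat_0$ to $A$.
\end{enumerate}
For \textsc{remove-token}, delete the token. Then, while some vertex of $\Low$ has fewer than $D/4$ edges to $\Sat$, remove it from $\Low$ and cancel its reservations.

\paragraph{Invariants.} For $y\in B$, let $p(y)$ be the load $y$ would have if every reserved edge had load $2$. We show that between requests:
\begin{enumerate}[(P1)]
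\item $v\in\Low$ if and only if $v$ has at least $D/4$ edges to $\Sat$;
\item each vertex of $\Low$ has at least $D/2$ reserved edges;
\item each edge has load at most $2$, and $p(y)\le D/2$ for all $y\in B$.
\end{enumerate}
As $\load(y)\le p(y)\le\sigma(y)$, property (P3) gives the bounds in the lemma. Property (P1) holds because $\sigma$ only increases during \textsc{add-token} and only decreases during \textsc{remove-token}. A removal does not increase $p$, so it also preserves (P2) and (P3). It remains to consider \textsc{add-token}.

\begin{claim}\label{cl:low}
At all times, $|\Low|\le N/D$.
\end{claim}
\begin{proof}
If $N<D/32$, then the total weight is below $D/8$, so $\Sat$ and $\Low$ stay empty. Otherwise, consider the moment just after a vertex is added in Step 2. By induction, $|\Low|\le N/D+1\le\gamma N/6$. A vertex of $\Sat$ has load at least $D/8$ or at least $D/16$ edges to $\Low$, so $|\Sat|\le 32N/D+16|\Low|$. Every vertex of $\Low$ has at least $D/4$ edges to $\Sat$. Hence \eqref{eq:sparse} gives $|\Low|/4\le\gamma(17|\Low|+32N/D)$, which implies the claim.
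\end{proof}

\paragraph{The steps are well-defined.} By (P1) and (P2), at least $D/2$ edges at $v$ are of the type required in Step 1. Before the request $\load(v)<D/2$, so one of them has load less than $1$. By Claim \ref{cl:low} and \eqref{eq:sparse}, every non-empty subgraph between $\Low$ and $B$ has a vertex of degree at most $2\gamma D$. Repeatedly deleting such a vertex, and directing its remaining edges away from it, gives the orientation in Step 3.

\paragraph{Correctness.} A newly added vertex has fewer than $D/4$ edges to $\Sat_0$, by (P1). It therefore reserves at least $3D/4-2\gamma D\ge D/2$ edges, which gives (P2). Step 1 keeps edge loads at most $2$. If $y\in\Sat_0$, then $p(y)$ does not change. Otherwise $p(y)<D/4$ before the request, and it grows by at most $1+4\gamma D\le D/4$. This gives (P3).

\paragraph{Complexity.} Each loop runs at most $N$ times, and the graph has $O(N)$ edges.
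\end{proof}

\section{A hierarchy of linked clusters}\label{sec:hierarchy}

This section concerns only the graph $G$. We split it recursively into clusters with well-connected boundaries, following the framework of \cite{R02,BKR}. Logarithmic size ratios are used for this purpose in \cite{HHR}. Weighing the cost of a partition against the logarithm of the shrinkage it achieves, on doubly exponential scales, is an idea we take from \cite{BJS}. We need properties which these works do not state, so we prove everything we use.

\begin{defn}[Linked sets]
A non-empty set $S\subseteq V$ is \emph{linked} if every non-empty $U\subseteq S$ satisfies
$$
\ext_S(U)\log(|S|/|U|)\le 4L\,\partial_SU .
$$
\end{defn}

The set $V$ is linked. Since $G$ is connected, every linked set induces a connected graph. Moreover, if $S$ is linked then
\begin{equation}\label{eq:linked}
\ext_S(U)\le7L\,\partial_SU\qquad\text{whenever } U\subseteq S,\ |U|\le2|S|/3 .
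\end{equation}

\begin{defn}[Compact sets]
Let $Y\subseteq V$ induce a connected graph with at least two vertices, and let $\pi$ be uniform on $Y$. We call $Y$ \emph{$\rho$-compact} if, for every integer $g\ge1$ and every length function on $G[Y]$ of volume at most $1$, there are $x\in Y$ and $Z\subseteq\Ball(x,\rho)$ such that
$$
\mathbb E_{u\sim\pi}\,d(x,u)\le\rho,\qquad \pi(Z)\ge2^{-g},\qquad d(u,v)\le\rho/g\ \text{ for all }u,v\in Z.
$$
\end{defn}

By duality, the first inequality implies that $\pi\times\pi$ is routable in $G[Y]$ with congestion $2\rho$. The following two lemmas are the results of this section.

\begin{lem}\label{lem:split}
Let $S$ be linked, with $|S|\ge2$. There are a partition of $S$ into linked sets, called \emph{children}, a set $Y\subseteq S$, an integer $h\ge1$ and a number $\rho>0$ with the following properties. Here $\pi$ is uniform on $Y$, and $\theta$ is the sum of the measures $\ext_X$ over all children $X$.
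\begin{enumerate}[(S1)]
\item Every child has size at most $2|S|/3$. Every child meeting $Y$ has size at most $(2/3)^h|S|$.
\item $Y$ is $\rho$-compact, and $\rho\,\theta(S)=O(Kh)$.
\item The demand $\theta\times\pi$ is routable in $G[S]$ with congestion $O(Kh)$ on the edges of $G[Y]$ and $O(K)$ on the other edges.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:hubs}
There is a constant $C\ge4$ such that the following holds. Let $Y$ be $\rho$-compact, let $\pi$ be uniform on $Y$, and let $k=2^j$ for an integer $j\ge C\Lambda$. Then there are distributions $\mu_1,\dots,\mu_k$ on $Y$ such that
$$
\frac1k\sum_{i=1}^k\big(j\,\mu_i\times\mu_i+\mu_i\times\pi\big)
$$
is routable in $G[Y]$ with congestion $O(\rho)$. If $j\ge L$, then the $\mu_i$ can be taken to be point masses.
\end{lem}

The factor $j$ in Lemma \ref{lem:hubs} is where we save a logarithm. Once traffic has been divided into $2^j$ groups, the next $j$ layers of switching together cost only as much as one layer on all of $Y$.

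\subsection{Three tools}

The first tool is the random partition of C\u{a}linescu, Karloff and Rabani \cite{CKR}.

\begin{lem}\label{lem:ckr}
Let $\ell$ be a length function on $G[S]$, let $x_1,\dots,x_k\in S$, and let $r\ge0$ and $\delta>0$. There are disjoint sets $X_i\subseteq\Ball(x_i,r+\delta)$ which cover $\bigcup_i\Ball(x_i,r)$ and satisfy $\sum_i\partial_SX_i\le2(1+\log k)\vol(\ell)/\delta$. In particular, $S$ has a partition $\mathcal P$ into subsets of balls of radius $\delta$ with $\cut(\mathcal P)\le L\,\vol(\ell)/\delta$.
\end{lem}
\begin{proof}
Choose $t\in[r,r+\delta]$ and an order of the centres uniformly at random. Assign each vertex to the first centre within distance $t$, if there is one. An edge $e$ contributes to the sum only if the first ball meeting $e$ contains exactly one of its ends. For the $i$-th closest centre to $e$, this requires that $t$ lies in an interval of length at most $\ell_e$ and that the centre precedes the $i-1$ closer ones. So $e$ contributes at most $2c_e\sum_{i\le k}\ell_e/(i\delta)$ in expectation. For the last statement, take $r=0$ and all vertices as centres.
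\end{proof}

The second tool makes any set linked.

\begin{lem}\label{lem:refine}
Every non-empty $R\subseteq V$ has a partition into linked sets such that the sum $\theta$ of the measures $\ext_X$ over the parts $X$ satisfies $\theta(U)\le2\,\ext_R(U)+4\,\partial_RU$ for all $U\subseteq R$.
\end{lem}
\begin{proof}
Choose a partition minimising $\sum_{u\in R}\theta(u)(L+\log|X(u)|)$, where $X(u)$ is the part containing $u$. The multipliers $L+\log|X(u)|$ lie in $[L,2L]$.

Splitting a part $X$ into $U$ and $X\setminus U$ changes the sum by at most $4L\,\partial_XU-\ext_X(U)\log(|X|/|U|)$. Hence $X$ is linked.

Now take a non-empty $U\subseteq R$, delete it from all parts, and make it a new part. The contribution of $R\setminus U$ grows by at most $2L\,\partial_RU$. The contribution of $U$ was at least $L\theta(U)$, and becomes at most $2L(\ext_R(U)+\partial_RU)$. Minimality gives the stated inequality.
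\end{proof}

The third tool finds a large ball in a linked set. For $|S|\ge2$, let $\bal(S)$ be the least value of $\cut(\mathcal P)$ over partitions of $S$ into parts of size at most $2|S|/3$.

\begin{lem}\label{lem:ball}
Let $S$ be linked, with $|S|\ge2$, let $\ell$ be a length function on $G[S]$, and let $r>0$. If every ball of radius $r$ has at most $2|S|/3$ vertices, then $\partial S+\bal(S)\le K\,\vol(\ell)/r$.
\end{lem}
\begin{proof}
Lemma \ref{lem:ckr} gives $\bal(S)\le L\,\vol(\ell)/r$. To bound $\partial S$, put $\delta=r/\Lambda$. For $0\le i<\Lambda$, let $k_i=2^{2^i}$ and $r_i=(\Lambda-1-i)\delta$. Let $\varphi_i$ be the largest $\ext_S$-measure of a union of at most $k_i$ balls of radius $r_i$. Since $k_{\Lambda-1}\ge n$, we have $\varphi_{\Lambda-1}=\partial S$.

Apply Lemma \ref{lem:ckr} to the balls attaining $\varphi_0$. The resulting sets lie in balls of radius $r$, so \eqref{eq:linked} gives $\varphi_0\le28L\,\vol(\ell)/\delta$.

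Next apply it to the balls attaining $\varphi_{i+1}$. The resulting sets $X$ lie in balls of radius $r_i$, and $\sum\partial_SX\le6\cdot2^i\,\vol(\ell)/\delta$. Fewer than $k_i$ of them have more than $|S|/k_i$ vertices, so these have total measure at most $\varphi_i$. Each of the others has $\ext_S(X)\le4L2^{-i}\partial_SX$, as $S$ is linked. Thus $\varphi_{i+1}\le\varphi_i+24L\,\vol(\ell)/\delta$. Summing over $i$, we get $\partial S\le28L\Lambda^2\,\vol(\ell)/r$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:split}}

Let $s=|S|$ and $W=\partial S+\bal(S)$. Note that $\bal(S)>0$. Applying \eqref{eq:linked} to the parts of a partition attaining $\bal(S)$ gives $W\le15L\,\bal(S)$.

\paragraph{Choosing $Y$ and $h$.} Consider triples $(Y,h,\mathcal P)$ in which $Y\subseteq S$ has size at least $s/3$, $h$ is a positive integer, and $\mathcal P$ partitions $Y$ into parts of size at most $(2/3)^hs$. Fix a triple minimising
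$$
J(Y,h,\mathcal P)=\frac{W+\cut(\mathcal P)}{h}+12K\,\partial_SY+\frac{W|Y|}{s},
$$
and set $W'=W+\cut(\mathcal P)$ and $\rho=100Kh/W'$. Comparing with the best triple of the form $(S,1,\cdot)$ shows that $J\le3W$. Hence
\begin{equation}\label{eq:basic}
W'\le3hW\qquad\text{and}\qquad\partial_SY\le\frac{W}{4K}<\bal(S).
\end{equation}
As $|S\setminus Y|\le2s/3$, the last inequality forces $|Y|>2s/3$.

For $U\subseteq Y$, let $\kappa(U)$ be the capacity of the edges which join different parts of $\mathcal P$ and have an end in $U$. If $|U|\le|Y|/2$, then deleting $U$ from $Y$ and from all parts gives another admissible triple. By minimality,
\begin{equation}\label{eq:trim}
\frac{\kappa(U)}{h}+12K\,c(U,S\setminus Y)+\frac{W|U|}{s}\le12K\,\partial_YU .
\end{equation}
In particular, $G[Y]$ is connected.

\begin{claim}
$Y$ is $\rho$-compact.
\end{claim}
\begin{proof}
Fix $g$ and a length function on $G[Y]$ of volume at most $1$. Let $r=3K/W$, and note that $r\le9Kh/W'$ by \eqref{eq:basic}. Extend the lengths to $G[S]$, giving length $2r$ to edges between $Y$ and $S\setminus Y$, and length $0$ to edges inside $S\setminus Y$. By \eqref{eq:basic}, the volume is now at most $5/2$. Since $5K/(2r)<W$, Lemma \ref{lem:ball} gives a ball $\Ball(x,r)$ with more than $2s/3$ vertices. This ball is too large to lie in $S\setminus Y$, and it cannot cross an edge of length $2r$. So it is a ball of $G[Y]$. From now on, all distances are in $G[Y]$.

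Let $U_t=Y\setminus\Ball(x,t)$. An edge $e$ leaves $U_t$ only for $t$ in an interval of length at most $\ell_e$, so $\int_0^\infty\partial_YU_t\,dt\le1$. For $t\ge r$ we have $|U_t|\le|Y|/2$, and \eqref{eq:trim} gives $\pi(U_t)\le18K\,\partial_YU_t/W$. Therefore
$$
\mathbb E_{u\sim\pi}\,d(x,u)=\int_0^\infty\pi(U_t)\,dt\le\frac{21K}{W}\le\rho .
$$

If $g\le4hW/W'$, then $2r\le\rho/g$ and we take $Z=\Ball(x,r)$. Suppose that $g>4hW/W'$. By averaging, there is $t\in[r,r+48Kh/W']$ with $\partial_YU_t\le W'/(48Kh)$. Put $Y'=\Ball(x,t)$, and note that $t\le\rho$. Apply Lemma \ref{lem:ckr} to $G[Y]$ with $\delta=\rho/(2g)$, and restrict the resulting partition to $Y'$. We get a partition $\mathcal P'$ of $Y'$ into parts of diameter at most $\rho/g$, with
$$
\cut(\mathcal P')\le\frac{2gL}{\rho}\le\frac{gW'}{4h}.
$$
If all parts had size at most $(2/3)^gs$, then $(Y',g,\mathcal P')$ would be admissible. Each of $W/g$, $\cut(\mathcal P')/g$ and $12K\,\partial_YU_t$ is at most $W'/(4h)$, so we would have
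$$
J(Y',g,\mathcal P')\le\frac{3W'}{4h}+12K\,\partial_SY+\frac{W|Y|}{s}<J(Y,h,\mathcal P),
$$
a contradiction. Thus some part has more than $(2/3)^gs\ge2^{-g}|Y|$ vertices, and we take it as $Z$.
\end{proof}

\paragraph{Choosing the children.} Let $\mathcal P_0$ consist of the parts of $\mathcal P$ and, if it is non-empty, the set $S\setminus Y$. The children are obtained by applying Lemma \ref{lem:refine} to each member of $\mathcal P_0$. Then (S1) holds. With $\theta_0=\sum_{R\in\mathcal P_0}\ext_R$, we have
\begin{equation}\label{eq:theta}
\theta(U)\le2\theta_0(U)+4\,\partial_SU\qquad\text{for all }U\subseteq S.
\end{equation}
In particular, $\theta(S)\le2(\partial S+2\,\partial_SY+2\,\cut(\mathcal P))\le4W'$, which completes (S2).

\paragraph{Routing to $Y$.} Let $c'_e=hc_e$ for the edges of $G[Y]$, and $c'_e=c_e$ for the other edges of $G[S]$. We show that
\begin{equation}\label{eq:hall}
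\theta(U)\le O(K)\,c'(U,S\setminus U)+8W'\pi(U)\qquad\text{for all }U\subseteq S.
\end{equation}
If $\pi(U)>1/2$, this follows from $\theta(S)\le4W'$. Otherwise $U'=U\cap Y$ has size at most $|Y|/2$, and $|U|\le2s/3$. An edge from $U\setminus Y$ to $Y$ either ends in $U'$ or leaves $U$. Using \eqref{eq:linked} and \eqref{eq:trim}, we get
\begin{align*}
\theta_0(U)&\le\ext_S(U)+2\kappa(U')+2c(U',S\setminus Y)+\partial_SU\\
&\le(7L+1)\,\partial_SU+(24Kh+2)\,\partial_YU'.
\end{align*}
Together with \eqref{eq:theta}, this gives \eqref{eq:hall}.

By \eqref{eq:hall} and the max-flow min-cut theorem, there is a flow with loads $O(K)c'_e$ in which each $u$ sends $\theta(u)$ and each $v$ absorbs at most $8W'\pi(v)$. Decompose it into paths, and distribute the flow of each path from its end according to $\pi$. The second step is a demand dominated by $8W'\,\pi\times\pi$, so it adds congestion at most $16W'\rho=O(Kh)$ in $G[Y]$. This proves (S3). \qed

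\subsection{Proof of Lemma \ref{lem:hubs}}

If $j\ge L$, then $k\ge|Y|$. Take point masses, using each vertex at most $2k/|Y|$ times. The demands $\mu_i\times\mu_i$ need no flow, and the rest is dominated by $2\,\pi\times\pi$.

Otherwise, let $g=\lfloor j/4\rfloor\ge j/8$. We build a flow in $G[Y]$ in $2k$ rounds, guided by the usual exponential potential (as in \cite{AAFPW}). Let $\eta=L/\rho$. For the current edge loads $f_e$, define
$$
\Phi=\sum_e\exp(\eta f_e/c_e),\qquad \ell_e=\frac{\partial\Phi}{\partial f_e}=\frac{\eta}{c_e}\exp(\eta f_e/c_e).
$$
Then $\vol(\ell)=\eta\Phi$, and initially $1\le\Phi\le n^2$. Flow is only ever added, so distances never decrease.

\paragraph{One round.} Let $M$ be the power of two with $\Phi\le M<2\Phi$. Apply compactness to $\ell/(\eta M)$ to obtain $x$ and $Z$. In terms of $\ell$, the set $Z$ lies in $\Ball(x,LM)$ and has diameter at most $LM/g$. By Markov's inequality, $T=\Ball(x,2LM)$ satisfies $\pi(T)\ge1/2$. Consider two families of pairs:
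\begin{itemize}
\item the pairs in $Z\times Z$, each with demand $g/(k|Z|^2)$ and \emph{threshold} $LM/g$;
\item the pairs in $Z\times T$, each with demand $1/(k|Z||T|)$ and \emph{threshold} $3LM$.
\end{itemize}
Each family has at least $4^{-g}|Y|^2$ pairs, and each pair is at distance at most its threshold. For every unit of its demand that we route, a pair pays a reward of twice its threshold. Among all flows which route at most the demand of each pair, add one which minimises the new value of $\Phi$ minus the reward.

The zero flow is a candidate, so $\Phi$ grows by at most the total available reward, which is $8LM/k\le16L\Phi/k$. After $2k$ rounds we thus have $\Phi\le n^2e^{32L}$. It follows that the final flow has congestion $O(\rho)$, and that $M$ takes $O(L)$ values.

Call a pair \emph{served} if its demand is routed in full. Call a round \emph{good} if at least $11/12$ of the pairs in each family are served.

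\begin{claim}
At least $k$ rounds are good.
\end{claim}
\begin{proof}
After a round, an unserved pair is at distance at least twice its threshold. Otherwise, sending slightly more flow along its shortest path would improve the objective. So in a round which is not good, at least $4^{-g}|Y|^2/12$ ordered pairs of one family pass their threshold. The two thresholds depend only on $M$, and a pair can pass a given threshold only once. Hence at most $24\cdot4^g$ rounds with a given $M$ are not good. In total there are $O(L4^g)=O(L\sqrt k)$ such rounds. As $k\ge(2L)^C$, this is at most $k$ when $C$ is large enough.
\end{proof}

\paragraph{The distributions.} Fix $k$ good rounds. In the $i$-th of them, let $Z'$ be the set of $u\in Z$ such that, in both families, at least $2/3$ of the pairs $(u,\cdot)$ are served. Each family excludes at most a quarter of $Z$, so $|Z'|\ge|Z|/2$. Let $\mu_i$ be uniform on $Z'$.

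For $u,u'\in Z'$, there are at least $|Z|/3$ vertices $v$ such that $(u,v)$ and $(u',v)$ are served in the first family. Splitting evenly over these $v$ routes $(g/k)\,\mu_i\times\mu_i$ with at most $12$ times the flow of this round.

To route $(1/k)\,\mu_i\times\pi$, let each $u\in Z'$ send $1/(k|Z'|)$, divided evenly among its served partners in the second family. This uses at most $3$ times the flow of the round, and each $v$ receives at most $3/(2k|T|)\le3\pi(v)/k$. From there, distribute the flow according to $\pi$. Over the $k$ rounds, these last steps form a demand dominated by $3\,\pi\times\pi$. Since $j\le8g$, the total congestion is $O(\rho)$. \qed

\section{Virtual circuits via Load-Oracle}\label{sec:routing}

We now prove Theorem \ref{thm:main}. The virtual network below concentrates traffic on its way up the hierarchy, as in a fat-tree \cite{Lei}, and connects it through a tree of expanders, as in \cite{ALM}.

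\paragraph{Pre-processing $G$.} Starting from $V$, apply Lemma \ref{lem:split} recursively until only singletons remain. We call the resulting sets \emph{clusters}. For a cluster $S$ with $|S|\ge2$, denote the objects from the lemma by $Y_S,h_S,\rho_S,\pi_S,\theta_S$, and let $N_S=\theta_S(S)$. Thus $N_S$ is the sum of $\partial X$ over the children $X$ of $S$. For a singleton $S=\{v\}$, let $N_S=\partial S$ and let $\pi_S$ be the point mass at $v$. In both cases $N_S\ge\partial S$.

The vertices of the virtual network $H$ are called \emph{ports}, and they are grouped into \emph{banks}. A \emph{link} from a set of $N$ ports to a set of $N'$ ports is a copy of the graph from Lemma \ref{lem:oracle}, and its \emph{width} is $N'$. Each cluster $S$ contributes the following.
\begin{itemize}
\item An \emph{entry bank} of $N_S$ ports. If $|S|\ge2$, it is divided into blocks, one of size $\partial X$ for each child $X$.
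\item If $S\ne V$, an \emph{ascent}. Start at the entry bank. While the current bank has $N>3\,\partial S$ ports, link it to a new bank of $\lceil N/2\rceil$ ports and move there. Link the last bank to the block of $S$ in the entry bank of its parent. All these links have width at least $\partial S$, and their total width is $O(N_S)$.
\item If $|S|\ge2$, a \emph{meeting tree} rooted at the entry bank. Each bank of this tree with $N\ge2$ ports is linked to two new banks, of sizes $\lceil N/2\rceil$ and $\lfloor N/2\rfloor$. The leaves are single ports, and a bank with $N$ ports has $N$ leaves in its subtree.
\end{itemize}
Every link satisfies $N'\le N\le3N'$. A port lies on the receiving side of at most one link and on the sending side of at most three. So $H$ has maximum degree at most $6D$.

\paragraph{Internal state.} We run one instance of \textsc{Load-Oracle} for each link. We also fix an embedding of $H$, which maps ports to vertices of $G$ and edges to paths between the images of their ends. The entry bank of $\{v\}$ is mapped to $v$. The embedding is chosen in Claim \ref{cl:embed} below.

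\paragraph{Algorithm.} To process \textsc{Connect $a$ $b$ $w$}, let $S$ be the smallest cluster containing $a$ and $b$.
\begin{enumerate}
\item Assign the call to a leaf $z$ of the meeting tree of $S$ with the least weight of calls assigned to it.
\item Start a token of weight $w$ at a port of the entry bank of $\{a\}$ where the least weight currently starts. Send it along the ascents to the entry bank of $S$, and then down the meeting tree to $z$. In each link, \textsc{add-token} chooses the edge to follow from the current port, and a copy of the token stays on that edge.
\item Do the same for $b$. The two routes meet at $z$, so their images form a walk from $a$ to $b$ in $G$. Return a path contained in this walk.
\end{enumerate}
To process \textsc{Disconnect}, remove all tokens of the call and cancel its assignment. The size of $H$ is polynomial in the total capacity, hence so is the time per request.

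\paragraph{Invariants.} We check that every use of \textsc{add-token} is allowed. By the cut condition, the calls with an end at $a$ weigh at most $N_{\{a\}}$, so weight at most $2\le D/2$ starts at any port. Any other port receives tokens through one link only, and so receives weight at most $D/2$ by Lemma \ref{lem:oracle}. By induction along the route, no port sends more than $D/2$ into a link.

The ascent of a cluster $X$ is used only by calls with exactly one end in $X$, once by each. These weigh at most $\partial X$, which is at most the width of each link in the ascent. The calls assigned to the meeting tree of $S$ join different children of $S$, so they weigh at most $N_S/2$. By Step 1, each leaf is therefore assigned calls of weight at most $2$, and tokens of weight at most $4$. So a link of width $N'$ in the meeting tree carries weight at most $4N'$.

Thus Lemma \ref{lem:oracle} applies throughout the game, and every edge of $H$ always has load at most $2$. It remains to find a good embedding. We first do this fractionally.

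\begin{claim}\label{cl:fractional}
One can give each bank $Q$ a distribution $\nu_Q$ on $V$, equal to $\pi_S$ for the entry bank of $S$, so that the following holds. The sum of the demands $N'\,\nu_Q\times\nu_{Q'}$ over all links, where the link goes from $Q$ into $Q'$ and has width $N'$, is routable in $G$ with congestion $O(L^2\Lambda^3)$.
\end{claim}
\begin{proof}
Give the distribution $\pi_S$ to the entry bank of $S$ and to the new banks of its ascent. All links of the ascent but the last contribute $O(N_S)\,\pi_S\times\pi_S$ in total. The last contributes $\partial S\cdot\pi_S\times\pi_P$, where $P$ is the parent of $S$. We route this through $\ext_S/\partial S$, which requires the demands $\ext_S\times\pi_S$ and $\ext_S\times\pi_P$. The first is trivial if $S$ is a singleton, and otherwise it is dominated by $\theta_S\times\pi_S$. The second sums to $\theta_P\times\pi_P$ over the children of $P$. So, for all ascents together, it suffices to route
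\begin{equation}\label{eq:ascent}
O(N_S)\,\pi_S\times\pi_S+2\,\theta_S\times\pi_S
\end{equation}
for each cluster $S$ with $|S|\ge2$.

Now consider the meeting tree of $S$. It has at most $2^j$ banks at depth $j$. If there are any, then $N_S>2^{j-1}$, so each has at most $\lceil N_S/2^j\rceil\le2N_S/2^j$ ports. Let $j_i=2^i\lceil C\Lambda\rceil$, and let $q\le\Lambda$ be the first index with $j_q\ge L$. For $0\le i\le q$, apply Lemma \ref{lem:hubs} to $Y_S$ with $j=j_i$, and give each bank at depth $j_i$ its own member of the resulting list. Every other bank below the root inherits the distribution of its parent. There are four kinds of links.
\begin{itemize}
\item Links ending at depth less than $j_0$ contribute at most $j_0N_S\,\pi_S\times\pi_S$. This needs congestion $O(\Lambda N_S\rho_S)$.
\item Let $i<q$, and take a bank at depth $j_i$ with distribution $\mu$. The links below it which end at depth less than $j_{i+1}$ contribute at most $j_i(2N_S/2^{j_i})\,\mu\times\mu$. By Lemma \ref{lem:hubs}, all such links need congestion $O(N_S\rho_S)$ for each $i$.
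\item Links ending at depth $j_i$ are routed through $\pi_S$. This requires at most $N_S\,\pi_S\times\pi_S$ for the sending side when $i=0$. In addition, each bank at a depth $j_i$, with distribution $\mu$, accounts for at most $(4N_S/2^{j_i})\,\mu\times\pi_S$. This covers the link entering it and the links below it which end at depth $j_{i+1}$. Again the congestion is $O(N_S\rho_S)$ for each $i$.
\item Links ending below depth $j_q$ join equal point masses and need no flow.
\end{itemize}
By (S2), the meeting tree needs congestion $O(\Lambda Kh_S)$ in $G[Y_S]$, and it uses no other edges.

Let $h_S(e)=h_S$ if $e$ is an edge of $G[Y_S]$, and $h_S(e)=1$ for the other edges of $G[S]$. Including \eqref{eq:ascent}, which we route using (S2) and (S3), the cluster $S$ causes congestion $O(\Lambda K)\,h_S(e)$ on each edge $e$ of $G[S]$. Fix an end $u$ of $e$. By (S1), the child of $S$ containing $u$ has size at most $(2/3)^{h_S(e)}|S|$. Hence the sum of $h_S(e)$ over the clusters containing $e$ is at most $\log_{3/2}n$. The total congestion is $O(\Lambda KL)=O(L^2\Lambda^3)$.
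\end{proof}

\begin{claim}\label{cl:embed}
There is an embedding of $H$ in which every edge $e$ of $G$ lies on the images of $O(L^2\Lambda^3)\,c_e$ edges of $H$.
\end{claim}
\begin{proof}
Map each port of each bank $Q$ to an independent random vertex drawn from $\nu_Q$. Then, for each edge of $H$ independently, draw a path between the images of its ends in proportion to the flow from Claim \ref{cl:fractional}. A link of width $N'$ has at most $3DN'$ edges, so the expected number of paths through $e$ is $O(L^2\Lambda^3)\,c_e$.

Partition the edges of $H$ into at most $12D$ matchings. Within one matching the paths are independent. By the Chernoff bound and a union bound over matchings and edges of $G$, with positive probability every matching puts $O(L^2\Lambda^3)\,c_e+O(\log n)$ paths on every edge $e$. As $c_e\ge1$, the claim follows.
\end{proof}

We fix one such embedding before the game begins, so the strategy is deterministic. Each edge of $H$ has load at most $2$, and so each edge $e$ of $G$ has load $O(L^2\Lambda^3)\,c_e$. This proves Theorem \ref{thm:main}. \qed

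\subsection{Proof of Theorem \ref{thm:competitive}}

Let $\alpha$ be the bound from Theorem \ref{thm:main}. We use the standard doubling argument. Let $\lambda$ be the least integer power of two which is at least every value of $\mathrm{OPT}_t$ so far, taking into account a call that has just arrived. Whenever $\lambda$ changes, we start a fresh copy of the algorithm for new calls, and leave the old calls on their paths. The congestion bounds of the copies form a geometric series. After dividing the weights by $\lambda$, we may therefore assume that $\mathrm{OPT}_t\le1$ at all times. Below, we apply Theorem \ref{thm:main} to a disconnected graph by treating each component separately.

If all capacities are equal, scale capacities and weights so that the capacities are $1$. Then the weights are at most $1$, and Theorem \ref{thm:main} applies. If all weights are equal, scale so that they are $1$, round the capacities down, and delete the edges of capacity $0$. The optimal routings remain feasible, and Theorem \ref{thm:main} applies again.

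In general, for a call $(a,b,w)$, let $\beta$ be the largest number such that $a$ and $b$ are connected by edges of capacity at least $\beta$. Note that $w\le\beta$. The call has \emph{class} $i\in\mathbb Z$ if
$$
2^i\le\max\{w,\beta/n^2\}<2^{i+1}.
$$
Let $G_i$ consist of the edges of capacity at least $2^i$.

We claim that the active calls of class $i$ separated by a cut weigh at most twice its capacity in $G_i$. If all of them have $w\ge2^i$, then an optimal routing sends them through $G_i$. Otherwise, one of them has $\beta\ge n^22^i$. The cut then contains an edge of capacity at least $n^22^i$, which exceeds the total capacity of the edges outside $G_i$. The claim follows in both cases.

So the calls of class $i$, with weights divided by $2^{i+1}$, satisfy the cut condition in $G_i$ with capacities $\lceil c_e/2^i\rceil$. We route each class by its own instance of Theorem \ref{thm:main}. A class then puts load at most $4\alpha c_e$ on an edge $e$, and no load if $2^i>c_e$.

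Finally, the ends of a call of class $i$ are separated by a cut whose edges all have capacity at most $\beta$. This cut has capacity less than $n^42^{i+1}$. Summing over pairs of vertices, the active calls of class $i$ weigh at most $n^62^{i+1}$. The classes with $n^62^{i+1}\le c_e$ thus put load at most $2c_e$ on $e$ altogether. Only $O(\log n)$ other classes use $e$, so the congestion is $O(\alpha\log n)$. \qed

\end{document}
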